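\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{quest}[thm]{Question}
\newtheorem{remark}[thm]{Remark}
\newtheorem{exl}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\val}{\operatorname{val}}

\begin{document}
\title{Smooth 4-manifolds with irrational stable genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed smooth 4-manifolds containing a square-zero homology class $A$ such that $\liminf g(nA)/n$ is irrational, where $g$ is the minimal genus of a smoothly embedded representative. In the same manifolds, the stable complexity of embedded surfaces is not piecewise linear on an isotropic subspace of second homology. Thus neither the integrality nor the polyhedrality of the Thurston norm survives in dimension four, even asymptotically.
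\end{abstract}

\maketitle

\section{Introduction}

The \emph{complexity} of a compact oriented surface $S$ with components $S_i$ is $\chi_-(S)=\sum_i\max\{0,-\chi(S_i)\}$. For a closed oriented smooth manifold $X$ of dimension 3 or 4 and a class $A\in H_2(X;\Z)$, let $x(A)$ be the least complexity of a smoothly embedded surface representing $A$. In dimension three, Thurston~\cite{Thurston} proved that $x$ extends to a seminorm whose unit ball is cut out by finitely many integral linear inequalities. In dimension four, the adjunction inequalities~\cite{KM,MST} bound $x$ from below on square-zero classes by integral linear functions. Building on work of Kronheimer~\cite{Kronheimer}, Friedl and Vidussi~\cite{FV} computed $x$ for a large family of circle bundles over 3-manifolds, and on square-zero classes their answer is the Thurston norm of the base; see also~\cite{Nagel,Nakashima} and the survey~\cite{DL}. They raise the question of how far the structural properties of the Thurston norm persist for 4-manifolds in general.

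Self-intersection contributes a quadratic term to $x$, and one should also expect errors of lower order. The form of the question most favorable to a positive answer therefore concerns a subgroup of $H_2(X;\Z)$ on which the intersection form vanishes, together with the \emph{stable complexity}
\[ \|A\|=\liminf_{n\to\infty}\frac{x(nA)}{n}. \]
We show that Thurston's theorem fails even in this form. Call a function on a real vector space \emph{piecewise linear} if it is continuous and is linear on each of finitely many polyhedral cones covering the space. Neither the cones nor the linear functions need be rational.

\begin{thm}\label{thm:main}
For every sufficiently large integer $N$, there are a closed oriented smooth 4-manifold $X$ and a subgroup $\Z^4\cong H\leq H_2(X;\Z)$ such that:
\begin{enumerate}
\item The intersection form vanishes on $H$.
\item Some $A\in H$ has irrational stable complexity, namely
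\[ \|A\|=\inf_{n\geq 1}\frac{x(nA)}{n}=4N+2+\frac{1+\sqrt5}{N}.\]
\item No piecewise linear function on $H\otimes\R$ agrees with $\|\cdot\|$ on $H$.
\end{enumerate}
\end{thm}

Our surfaces are smoothly embedded, while our lower bounds hold for arbitrary continuous maps of surfaces. The theorem therefore also holds with locally flat surfaces in the definition of $x$.

For continuous maps, irrational values were already known. Zhuang~\cite{Zhuang} found finitely presented groups with irrational stable commutator length (see also~\cite[Chapter 5]{scl} and~\cite{FFL}), and such examples lead to irrational Gromov norms on second homology~\cite{HL}. Gabai~\cite{Gabai} showed that in a 3-manifold continuous maps do no better than embeddings, but this is false in dimension four, as the adjunction inequality shows. The existing examples come with no control on the double points of nearly extremal surfaces, and a surface representing a proper multiple of a class has no dual sphere with which to remove them. To our knowledge, Theorem~\ref{thm:main} gives the first irrational value, and the first failure of piecewise linearity, for smoothly embedded surfaces.

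The minimal genus $g(A)$ is usually defined using connected surfaces, and the same phenomenon occurs for it.

\begin{cor}\label{cor:genus}
There is a square-zero class $A$ in a closed smooth 4-manifold for which $\liminf g(nA)/n$ is irrational. In particular, $g(nA)$ is not eventually a quasi-polynomial in $n$.
\end{cor}
\begin{proof}
Take $A$ as in Theorem~\ref{thm:main}. Since $x(nA)>0$, we have $2g(nA)-2\geq x(nA)\geq n\|A\|$. The proof of the theorem produces surfaces $S$ representing multiples $nA$, with $\chi_-(S)/n$ arbitrarily close to $\|A\|$, whose components have positive genus and trivial normal bundle. Each component has a connected $m$-fold cyclic cover embedded in the boundary of its tubular neighborhood. If $S$ has $\ell$ components, tubing these covers together gives
\[2g(mnA)-2\leq m\chi_-(S)+2(\ell-1).\]
Letting $m\to\infty$ shows that $\liminf g(nA)/n=\|A\|/2$.
\end{proof}

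In a 3-manifold, parallel copies of a minimizing surface are again minimizing. For our class this fails no matter which multiple one starts from.

\begin{cor}\label{cor:parallel}
There is a square-zero class $A$ in a closed smooth 4-manifold such that for every $n\geq1$ there is an $m\geq 1$ with $x(mnA)<m\,x(nA)$.
\end{cor}
\begin{proof}
The rational number $x(nA)/n$ is strictly greater than $\|A\|$. So one of the surfaces $S$ used above represents some $mA$ and has $\chi_-(S)/m<x(nA)/n$. Now take $n$ parallel copies of $S$.
\end{proof}

It also follows that no inequality of adjunction type can be asymptotically sharp for $A$. If an integral cohomology class $\kappa$ satisfies $\langle\kappa,nA\rangle\leq x(nA)$ for all $n$, and $N\geq4$, then $\langle\kappa,A\rangle\leq 4N+2$. The resulting bound is off by an amount linear in $n$.

Our lower bounds come from the fundamental group, and say nothing about the following.

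\begin{quest}
Can a square-zero class in a closed, simply connected, smooth 4-manifold have irrational stable complexity?
\end{quest}

We construct nearly optimal surfaces only for a sparse set of multiples of $A$, and we do not settle the next question either.

\begin{quest}
If $A\cdot A=0$, must $x(nA)/n$ converge? Must $\|\cdot\|$ be subadditive on a subgroup where the intersection form vanishes?
\end{quest}

\begin{remark}
The source of both phenomena is a punctured torus bundle over an annulus, with Anosov monodromy. A very long simple closed curve in a fiber can be shortened by carrying it along a spiral in the base, provided that its slope is close to the expanding direction. This sweeps out an annulus, so it costs no complexity, and the annulus is embedded because the spiral is. An irrational direction in homology therefore becomes asymptotically cheap. Most of the work goes into proving that nothing else is cheaper, with an exact constant.
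\end{remark}

\section{Proof of Main Result}

Our manifolds are doubles of the following 4-manifolds with boundary.

\begin{exl}\label{exl:W}
Let $\Sigma$ be the once-punctured torus obtained from $\R^2/\Z^2$ by replacing the origin with its circle of directions. Let $h\colon\Sigma\to\Sigma$ be induced by $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. The two coordinate circles through the origin give disjoint arcs $d_a$ (vertical) and $d_b$ (horizontal), which cut $\Sigma$ into a disc $\Sigma^\circ$. The group $F=\pi_1(\Sigma)$ is free on the dual generators $a$ and $b$, of directions $(1,0)$ and $(0,1)$. We also write $b$ for a straight vertical curve missing $d_a$. For $k\geq1$ the straight simple closed curve $h^k(b)$ has class $(\alpha_k,\beta_k)=(1,1),(3,2),(8,5),\dots$. It crosses $d_a$ exactly $\alpha_k$ times and $d_b$ exactly $\beta_k$ times, always positively.

Since $\operatorname{Out}(F)=\operatorname{GL}_2(\Z)$, up to an inner automorphism $h$ induces
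\[ \varphi(a)=aab,\qquad \varphi(b)=ab. \]
The mapping torus $M=(\Sigma\times\R)/\big((y,s+10)\sim(h(y),s)\big)$ has fundamental group
\[G=\langle F,t\mid twt^{-1}=\varphi(w) \text{ for } w\in F\rangle.\]
As $h_*-1$ is invertible on $H_1(\Sigma;\Z)$, we have $H_2(M)=0$, and every curve in a fiber is null-homologous in $M$.

Fix $N\geq2$. Take a thin annular neighborhood of $h(b)$, and a spanning arc $\zeta_0$ of it such that $\zeta_0$ and $h^{-1}(\zeta_0)$ both lie in $\Sigma^\circ$ and $h(b)$ reads $ab$ starting from $\zeta_0$. Let $\xi$ be an embedded spiral in this annulus that has its ends on $\zeta_0$, is nearly parallel to $h(b)$, and winds $N$ times. Let
\[ D=\xi\times[-4,-2]\subset M. \]
Let $V\subset M$ be the genus three handlebody obtained from $\Sigma\times[-3,3]$, shrunk slightly away from $\partial M$, by adding a thin 1-handle along the part of $\partial D$ below level $-3$. It has meridian discs $\Delta_a=d_a\times[-3,3]$ and $\Delta_b=d_b\times[-3,3]$, together with the cocore $\Delta_c$ of the new handle. We name the dual generators of $\pi_1(V)$ so that $\partial D$ reads $(ab)^Nc$. Thus
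\[ c=(ab)^{-N}\quad\text{in } G. \]
Let $O\subset M$ be a tubular neighborhood of $b\times\{0\}$.

Put $E=M\times[0,1]$, a $\Sigma$-bundle over the annulus $(\R/10\Z)\times[0,1]$ with coordinates $(s,\rho)$. We regard $V$ as lying in $M\times\{1\}$ and $O$ as lying in $M\times\{0\}$. Join $E$ to an oppositely oriented copy $\overline E$ to form
\[ W_0=E\;\cup\;\big((V\sqcup O)\times[-1,1]\big)\;\cup\;\overline E. \]
For each $e\in\{a,b,c\}$, a collar $\Delta_e\times I\subset V$ gives a copy of $\Delta_e\times(I\times[-1,1])$ in $W_0$. Replace the square $I\times[-1,1]$ in this product by its interior connected sum with a torus. Call the result $W$.

The manifold $W$ is homotopy equivalent to the following complex $Y$. Join $M$ to a copy $\overline M$ by an edge $\sigma$. For each $e\in\{a,b,c\}$, attach a once-punctured torus $\Pi_e$ along the loop
\[\gamma_e=e\,\sigma\,\overline e^{\,-1}\sigma^{-1}.\]
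Finally, attach an annulus $Z$ joining $b$ to $\overline b$. The exact sequence of the pair $(Y,M\sqcup\overline M)$ shows that $H_2(W;\Z)\cong\Z^4$. We give a class the coordinates $(n_a,n_b,n_c,u)$ if the part in $E$ of a representative has boundary $n_aa+n_bb+n_cc\in H_1(V)$ and $-ub\in H_1(O)$.

The reflection of $W$ exchanging $E$ and $\overline E$ reverses orientation and acts by $-1$ on $H_2(W)$. Hence the intersection form of $W$ is zero, and every closed oriented surface in $W$ has trivial normal bundle.
\end{exl}

\begin{prop}\label{prop:surfaces}
There is a constant $c_0$ such that for every $k\geq1$ the manifold $W$ contains smoothly embedded connected closed oriented surfaces $P,Q,S_k,R_k$ of positive genus, with $P,Q,S_k$ pairwise disjoint, whose classes and complexities are as follows.
\[
\begin{array}{c|c|c}
 &\text{class}&\chi_-\\ \hline
P&(0,N,1,0)&2N+2\\
Q&(N,N,1,0)&4N\\
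S_k&(\alpha_k,\beta_k,0,0)&2(\alpha_k+\beta_k)+c_0\\
R_k&(\alpha_k,\beta_k,0,1)&2(\alpha_k+\beta_k)
\end{array}
\]
\end{prop}

\begin{proof}
Suppose $S'\subset E$ is a properly embedded oriented surface with boundary in $V\sqcup O$, and that $\partial S'$ crosses each $\Delta_e$ transversely and positively, $n_e$ times. After a small isotopy, the double $S'\cup(\partial S'\times[-1,1])\cup\overline{S'}\subset W_0$ meets $\Delta_e\times(I\times[-1,1])$ in $n_e$ parallel squares. It therefore determines a closed surface in $W$ with Euler characteristic
\[2\chi(S')-2(n_a+n_b+n_c).\]
Disjoint surfaces give disjoint surfaces. So it suffices to construct suitable halves in $E$.

For $Q$, push the disc $D$ slightly into the interior of $E$.

For $P$, take a nearby disjoint parallel copy $\xi'$ of $\xi$, and let $\zeta\subset\zeta_0$ join its ends. The knot
\[ J=(\xi'\times\{-4\})\cup(\partial\xi'\times[-4,-1])\cup(\zeta\times\{-1\})\subset V \]
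is disjoint from $D$, crosses $\Delta_c$ once, and misses $\Delta_a$ and $\Delta_b$. In the trivialization of $E$ over $0<s<10$, it lies over $[6,9]\times\{1\}$, in a thin neighborhood of $b$. Choose an embedded strip in $(0,10)\times(\frac12,1]$ that joins $[6,9]\times\{1\}$ to $[1,2]\times\{1\}$ and is a product near its ends. Carrying $J$ along the strip sweeps out an embedded annulus. Its other boundary component lies in $\Sigma\times[1,2]\subset V$, crosses $\Delta_b$ positively $N$ times, and misses $\Delta_a$ and $\Delta_c$. Since $J\cap D=\emptyset$, this annulus misses the pushed-in copy of $D$.

For the remaining surfaces, choose a path in the base that starts at $(0,1)$, runs straight to $(0,\frac12)$, and then winds $k$ times in the direction of decreasing $s$ to end at $(0,\frac14)$. Arrange that $\rho$ is strictly decreasing along it, so that it is embedded. Carrying $h^k(b)\subset\Sigma\times\{0\}$ along this path gives an embedded annulus whose other end is $b$. The path misses the strip and the projection of $D$, so this annulus is disjoint from the previous two surfaces. For $S_k$, cap it off with a fixed connected Seifert surface for $b$ in $M\times\{\frac14\}$. For $R_k$, instead continue straight to $\rho=0$, ending in $O$.
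\end{proof}

\subsection{Background results}

A \emph{quasimorphism} on a group is a real function $\psi$ whose \emph{defect} $\sup|\psi(gg')-\psi(g)-\psi(g')|$ is finite. Its homogenization $\lim\psi(g^n)/n$ is a quasimorphism that is linear on cyclic subgroups and invariant under conjugation. We need two standard inequalities. The first is the easy half of Bavard duality. The second says that a commutator of free generators has stable commutator length $1/2$.

\begin{thm}[\cite{Bavard}; see {\cite[Chapters 2 and 4]{scl}}]\label{thm:bavard}
Let $S$ be a compact oriented surface with no closed components and no disc components.
\begin{enumerate}
\item Let $\psi$ be a homogeneous quasimorphism on $G$ of defect at most $d$. If a map $S\to M$ sends the boundary components to the conjugacy classes of $g_1,\dots,g_\ell$, then $\sum_i\psi(g_i)\leq-d\,\chi(S)$.
\item If $\Pi$ is a once-punctured torus and $(S,\partial S)\to(\Pi,\partial\Pi)$ has degree $n$, then $-\chi(S)\geq|n|$.
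\end{enumerate}
\end{thm}

Put $\tau=(\sqrt5-1)/2$ and $\lambda=\tau^{-2}$, so that $\lambda^{-1}=1-\tau$. Define homomorphisms $\theta,\nu\colon F\to\R$ by
\[ \theta(a)=-\tau,\quad\theta(b)=1,\qquad \nu(a)=\tau^{-1},\quad\nu(b)=1. \]
Then $\theta\circ\varphi=\lambda^{-1}\theta$ and $\nu\circ\varphi=\lambda\nu$.

Let $\cC$ be the Cayley tree of $F$, with edges of lengths $\nu(a)$ and $\nu(b)$, oriented by the generators. An oriented segment is \emph{positive} if it always follows this orientation, \emph{negative} if it always opposes it, and \emph{monotone} in either case. Let $f\colon\cC\to\cC$ extend $\varphi$ linearly over edges. This map is onto and $\lambda$-Lipschitz, and it stretches each monotone segment by the factor $\lambda$ onto a monotone segment.

\begin{thm}[\cite{Cooper,GJLL}]\label{thm:tree}
\leavevmode
\begin{enumerate}
\item There is a constant $B>0$ such that, for all $k\geq0$ and $r\in[p,q]\subset\cC$, the point $f^k(r)$ is within $B\lambda^k$ of $[f^k(p),f^k(q)]$.
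\item The metric quotient $\pi\colon\cC\to\cT$ of the pseudometric $\lim_k\lambda^{-k}d(f^k(p),f^k(q))$ is an $\R$-tree. The group $G$ acts on $\cT$, with $F$ acting by isometries and $\pi$ being $F$-equivariant. The element $t$ multiplies distances by $\lambda$ and satisfies $t\circ\pi=\pi\circ f$.
\end{enumerate}
\end{thm}

Part (1) is the bounded cancellation lemma for $f$, iterated by summing a geometric series. Part (2) is the usual limit tree of a train track map. Passing to the limit in (1) gives
\begin{equation}\label{eqn:fiber}
\pi(p)=\pi(q)\text{ and }r\in[p,q]\quad\Longrightarrow\quad d(\pi(p),\pi(r))\leq B.
\end{equation}

\subsection{Quasimorphisms with prescribed lower bounds}

The next result is a weighted counting construction on $\cT$, in the tradition of Brooks~\cite{Brooks} and Epstein--Fujiwara~\cite{EF}; compare also~\cite{CFL}. We have no useful control over the defect. What matters is that the lower bound has no additive error.

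For a cyclically reduced word $w$, let $s_L(w)$ count the maximal runs of inverse letters in the cyclic word $w$ that contain fewer than $L$ letters $b^{-1}$. If all letters of $w$ are inverse letters, set $s_L(w)=0$.

\begin{prop}\label{prop:qm}
Let $\epsilon=\pm1$, and let $\omega\colon\{a^{\pm1},b^{\pm1}\}\to[0,\infty)$ be extended additively to reduced words. Suppose there is a $\delta>0$ such that, for all $j\geq1$, the quantity
\[ m_j(e)=\epsilon(1-\lambda^{-j})\theta(e)-\omega(e)-\omega\big(\varphi^j(e)^{-1}\big) \]
is at most $0$ for each letter $e$, and is at most $-\delta$ for $e=b^{-1}$. Then there are a constant $K>0$, an integer $L>0$, and a homogeneous quasimorphism $\psi$ on $G$ such that every cyclically reduced $w\in F$ satisfies
\[ \psi(w)\geq\epsilon\,\theta(w)-\omega(w)-K s_L(w). \]
\end{prop}

\begin{proof}
Put $B'=2B+4$ and $K=2B'$. Choose an integer $L\geq6B$ with $\delta(L-B')\geq2B'$.

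Extend $\theta$ and $\omega$ to oriented segments $U\subset\cC$, counting partial edges proportionally. Note that $|\theta(U)|$ is at most the length of $U$. A \emph{run} of $U$ is a maximal monotone subsegment. A negative run is \emph{short} if its $b^{-1}$-labeled portions have total length less than $L$, and is \emph{long} otherwise. Write $s(U)$ and $l(U)$ for the numbers of short and long negative runs. Then $U$ has at most $2s(U)+2l(U)+1$ runs. Define
\[ \val(U)=\epsilon\,\theta(U)-\omega(U)-Ks(U). \]
If $U$ is cut into two segments $U_1$ and $U_2$, then
\begin{equation}\label{eqn:cut}
\val(U)\leq\val(U_1)+\val(U_2)+2K.
\end{equation}

Call a point $r$ of $U=[p,q]$ \emph{deep} if it is the midpoint of a monotone subsegment $[r_-,r_+]\subset U$ of length greater than $2B$. For such an $r$ and any $k\geq0$, the path $f^k|_U$ visits $f^k(r)$ only at $r$. Indeed, $f^k$ is injective on $[r_-,r_+]$. If $r'\in[p,r_-]$ had $f^k(r')=f^k(r)$, then Theorem~\ref{thm:tree}(1) applied to $r_-\in[r',r]$ would give $\lambda^kd(r_-,r)\leq B\lambda^k$, which is false. The same argument applies to $[r_+,q]$. It follows that
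\begin{equation}\label{eqn:deep}
f^k\text{ embeds the deep points of }[p,q]\text{ in }[f^k(p),f^k(q)]\text{, preserving direction.}
\end{equation}
In particular, the set of deep points has length at most $d(\pi(p),\pi(q))$.

\medskip\noindent\emph{Step 1. For all $p,q\in\cC$ we have $\val([p,q])\leq2d(\pi(p),\pi(q))+2B$.}

Let $R$ be the length of the set of deep points of $U=[p,q]$. All but length $2B$ of each run is deep, so $U$ has length at most $R+2B+4Bs(U)+4Bl(U)$. Each long run has deep part of length at least $L-2B\geq4B$, so $4Bl(U)\leq R$. Since $K\geq4B$, we get $\val(U)\leq2R+2B$.

\medskip\noindent\emph{Step 2. There is a constant $C_1\geq 0$ such that, for all $p,q\in\cC$ and $j\geq0$,}
\[\val([p,q])+\val([f^j(q),f^j(p)])\leq C_1.\]

Write $U=[p,q]$ and $U^*=[f^j(q),f^j(p)]$. For $j=0$ the $\theta$-terms cancel and the sum is at most $0$. So assume $j\geq1$.

Let $\Theta\colon\cC\to\R$ extend $\theta$ linearly over edges. The function $\Theta\circ f-\lambda^{-1}\Theta$ is continuous and $F$-invariant, hence bounded. Summing a geometric series gives $|\Theta\circ f^j-\lambda^{-j}\Theta|\leq C_0$, with $C_0$ independent of $j$. Therefore
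\[ \val(U)+\val(U^*)\leq2C_0+\epsilon(1-\lambda^{-j})\theta(U)-\omega(U)-\omega(U^*)-Ks(U). \]
Call a full edge of $U$ deep if all its points are deep. By~\eqref{eqn:deep}, $\omega(U^*)$ is at least the sum of $\omega(\varphi^j(e)^{-1})$ over the labels $e$ of the deep edges. Edges have length less than $2$, so the deep edges cover all but length $B'$ of each run. In particular, each long run contains at least $L-B'$ deep edges labeled $b^{-1}$. Hence
\begin{align*}
\val(U)+\val(U^*)&\leq2C_0+B'\big(2s(U)+2l(U)+1\big)+\sum_{\text{deep edges}}m_j(e)-Ks(U)\\
&\leq2C_0+B'+(2B'-K)s(U)+\big(2B'-\delta(L-B')\big)l(U)\\
&\leq2C_0+B'.
\end{align*}

\medskip\noindent\emph{Step 3. There is a constant $C_2\geq 0$ such that, whenever $j\geq0$, $\pi(p')=t^j\pi(p)$ and $\pi(q')=t^j\pi(q)$,}
\[\val([p,q])+\val([q',p'])\leq C_2.\]

If $d(\pi(p'),\pi(q'))\leq2B$, then also $d(\pi(p),\pi(q))\leq2B$, and Step 1 bounds both terms. So suppose that $d(\pi(p'),\pi(q'))>2B$.

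Let $p''$ and $q''$ be the nearest points to $p'$ and $q'$ on $[f^j(p),f^j(q)]$. By~\eqref{eqn:fiber}, $\pi$ maps $[f^j(p),p']$ into the $B$-ball about $\pi(p')$, and maps $[f^j(q),q']$ into the $B$-ball about $\pi(q')$. These two segments are therefore disjoint. They contain $p''$ and $q''$ respectively, so $p''$ precedes $q''$ on $[f^j(p),f^j(q)]$, and $[p',q']$ is the concatenation of $[p',p'']$, $[p'',q'']$ and $[q'',q']$.

The path $f^j|_{[p,q]}$ covers the geodesic between its endpoints. So we can choose $p_0\in[p,q]$ with $f^j(p_0)=p''$, and then $q_0\in[p_0,q]$ with $f^j(q_0)=q''$. Each of the four segments $[p,p_0]$, $[q_0,q]$, $[q',q'']$ and $[p'',p']$ has endpoints whose images in $\cT$ are at distance at most $B$. By Step 1, each has value at most $4B$. Applying~\eqref{eqn:cut} four times, and Step 2 to $[p_0,q_0]$, we may take $C_2=C_1+16B+8K$.

\medskip\noindent\emph{Step 4. Construction of $\psi$.}

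For $y,z\in\cT$, let
\[ v(y,z)=\sup\big\{\val([p,q])\;:\;k\in\Z,\ \pi(p)=t^ky,\ \pi(q)=t^kz\big\}. \]
This function is $G$-invariant. Given one segment in the supremum for $v(y,z)$ and one in the supremum for $v(z,y)$, apply Step 3 starting from whichever has the smaller $k$. This gives
\[v(y,z)+v(z,y)\leq C_2,\]
and in particular $v$ is finite. The path $\pi|_{[p,q]}$ covers the geodesic between its endpoints, so~\eqref{eqn:cut} gives
\[v(y,z)\leq v(y,y')+v(y',z)+2K\qquad\text{for } y'\in[y,z].\]

Put $C_3=C_2+2K$ and
\[ \Phi(y,z)=\sup\sum_{i=1}^n\big(v(y_{i-1},y_i)-C_3\big), \]
where the supremum is over all $n\geq 1$ and all sequences $y=y_0,\dots,y_n=z$ in order along $[y,z]$. Two such subdivisions, with $n$ and $n'$ pieces, have a common refinement with at most $n+n'$ pieces. Passing to it requires at most $n+n'$ cuts in total. The two inequalities for $v$ therefore give
\[\Phi(y,z)+\Phi(z,y)\leq0,\]
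so $\Phi$ is finite. For $y'\in[y,z]$, concatenating and cutting subdivisions shows that
\[ 0\leq\Phi(y,z)-\Phi(y,y')-\Phi(y',z)\leq2K+C_3. \]

The function $\Psi(y,z)=\frac12(\Phi(y,z)-\Phi(z,y))$ is thus $G$-invariant, antisymmetric, and additive along segments up to bounded error. Moreover
\[\Psi\geq\Phi\geq v-C_3.\]
Every triangle in $\cT$ is a tripod, so $g\mapsto\Psi(\pi(1),g\pi(1))$ is a quasimorphism on $G$. Let $\psi$ be its homogenization. For cyclically reduced $w\in F$,
\[ \psi(w)\geq\lim_{n\to\infty}\frac{\val([1,w^n])}{n}=\epsilon\,\theta(w)-\omega(w)-Ks_L(w).\qedhere \]
\end{proof}

We use Proposition~\ref{prop:qm} twice. By a \emph{positive word} we mean a nonempty cyclic word in the letters $a,b,c$, without inverses.

\begin{exl}\label{exl:psi}
Take $\epsilon=1$ and $\omega(a^{-1})=\tau$, with $\omega=0$ on the other letters. Clearly $m_j(a)\leq0$, while
\[ m_j(a^{-1})=-\lambda^{-j}\tau,\qquad m_j(b^{-1})\leq-\tau,\qquad m_j(b)=1-\lambda^{-j}-\tau\alpha_j. \]
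The last quantity is zero for $j=1$, and is negative for $j\geq2$ because then $\alpha_j\geq3$. We obtain $\psi$, $K$ and $L$, none of which depends on $N$. Let $d$ be the defect of $\psi$. From now on we assume that
\begin{equation}\label{eqn:N}
\tau N\geq d\qquad\text{and}\qquad\tau(N-L)\geq K.
\end{equation}

Put $\Lambda(n_a,n_b,n_c)=n_b-\tau n_a-Nn_c$. For a positive word $\mathbf w$, let $\Lambda(\mathbf w)$ be the value of $\Lambda$ on its letter counts. We claim that
\begin{equation}\label{eqn:psi}
\psi(\mathbf w)\geq\Lambda(\mathbf w),\qquad\text{and}\qquad\Lambda(\mathbf w)\leq-\tau N\ \text{ if $\mathbf w$ is trivial in $G$.}
\end{equation}

Substitute $c=(b^{-1}a^{-1})^N$ in $\mathbf w$, and cancel adjacent inverse pairs until a cyclically reduced word $w$ remains. Since $\theta(ab)=1-\tau$, we have
\[\Lambda(\mathbf w)=\theta(w)-\tau Nn_c.\]
If $w$ is trivial then $\theta(w)=0$ and $n_c\geq1$, which proves the second claim.

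For the first claim, let $\mu$ be the number of letters $a^{-1}$ that were cancelled. Then $\omega(w)=\tau(Nn_c-\mu)$, so
\[ \psi(w)\geq\Lambda(\mathbf w)+\tau\mu-Ks_L(w). \]
A copy of $c$ can lose letters only from its two ends, so its surviving letters are consecutive in $w$. Each run counted by $s_L(w)$ therefore contains everything that survives of some copy of $c$. That copy retains fewer than $L$ letters $b^{-1}$, hence at most $L$ letters $a^{-1}$. Thus $\mu\geq(N-L)s_L(w)$, and the claim follows from~\eqref{eqn:N}.
\end{exl}

\begin{exl}\label{exl:psieta}
For $0<\eta\leq1$, take $\epsilon=-1$ and
\[ \omega(a)=\eta^2\nu(a),\qquad\omega(b)=\eta^2\nu(b),\qquad\omega(a^{-1})=1,\qquad\omega(b^{-1})=1-\eta. \]
Every term of $m_j(b)$ and of $m_j(a^{-1})$ is nonpositive. Since $\varphi^j(a)$ contains the letter $a$, we have $m_j(a)\leq\tau-1<0$. Finally,
\[ m_j(b^{-1})=\eta-\lambda^{-j}-\eta^2\lambda^j\leq-\eta. \]
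So there is a homogeneous quasimorphism $\psi_\eta$, of defect at most some $d_\eta>0$, such that
\begin{equation}\label{eqn:psieta}
\psi_\eta(b^{-1})\geq\eta,\qquad\text{and}\qquad\psi_\eta(w)\geq-\theta(w)-\eta^2\nu(w)\ \text{ for positive words $w$ in $a,b$.}
\end{equation}
\end{exl}

\subsection{Proof of Theorem~\ref{thm:main}}

We first reduce lower bounds in $W$ to lower bounds in $M$. The covering trick in the proof is that of~\cite[Chapter 2]{scl}, and the decomposition along arcs is the usual one for free products, as in~\cite{sails}.

\begin{prop}\label{prop:cut}
Let $S\to W$ be a continuous map of a closed oriented surface representing $(n_a,n_b,n_c,u)$, where $n_a,n_b,n_c\geq0$. Then there are an integer $m\geq1$ and a map $S'\to M$ of a compact oriented surface without closed components such that:
\begin{enumerate}
\item Each component of $\partial S'$ is labeled by a positive word or by a nonzero power of $b$, and represents the conjugacy class of its label. The words have total letter counts $m(n_a,n_b,n_c)$, and the powers have total exponent $-mu$.
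\item $\chi_-(S)\geq2(n_a+n_b+n_c)-2\chi(S')/m$.
\end{enumerate}
\end{prop}

\begin{proof}
Replace $W$ by the complex $Y$, and write $n=n_a+n_b+n_c$. Make the map transverse to the core of $Z$ and to a boundary-parallel circle in each $\Pi_e$. Compress every preimage curve that has degree zero over its circle. Then discard the components of $S$ that miss all four circles; these are null-homologous because $H_2(M)=H_2(\Pi_e)=0$. Neither operation increases $\chi_-$ or changes the homology class.

Cut along the remaining curves. They are essential in the adjacent pieces of $Y$, so no discs appear. By Theorem~\ref{thm:bavard}(2), the parts mapping to the $\Pi_e$ contribute at least $n$ to $\chi_-(S)$. The remaining part $S_1$ maps to $M\cup\sigma\cup\overline M$ and satisfies
\[ \chi_-(S)\geq n-\chi(S_1). \]
Its boundary consists of nonzero powers of the $\gamma_e$, of total degree $n_e$ for each $e$, together with nonzero powers of $b$ and $\overline b$, of total exponents $-u$ and $u$.

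Next we remove the negative powers of the $\gamma_e$. Let $k$ be a large common multiple of all the boundary degrees. Each component of $S_1$ has a finite cover in which every boundary curve over a $\gamma_e$ has degree $\pm k$. For a component with $\chi<0$, cap each boundary curve of degree $i$ with a disc containing a cone point of order $k/|i|$, and take a finite manifold cover of the resulting hyperbolic orbifold. For an annulus with one boundary curve $\gamma_e^i$, cyclic syllable length in the free product $G*\overline G$ shows that the other is some $\gamma_{e'}^{\pm i}$, so a cyclic cover will do.

Taking several copies of these covers, we obtain a cover of $S_1$ of constant degree $m$. Glue together boundary curves of opposite degrees over the same $\gamma_e$ for as long as possible. This does not change the Euler characteristic. Since $n_e\geq0$, only positive powers of the $\gamma_e$ remain.

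Now make the map transverse to the midpoint of $\sigma$, compress all circles in the preimage, and discard closed components. The resulting surface $S_2$ has no disc components, because its boundary curves are essential. So $-\chi(S_2)=\chi_-(S_2)\leq-m\chi(S_1)$.

Each $\gamma_e$ crosses the midpoint of $\sigma$ twice, so the preimage of the midpoint consists of exactly $mn$ arcs. Cutting along them gives surfaces $S_3\to M$ and $S_4\to\overline M$ with
\[ -\chi(S_2)=mn-\chi(S_3)-\chi(S_4). \]
Both $S_3$ and the orientation reversal of $S_4$ satisfy (1). Let $S'$ be whichever has the larger Euler characteristic. Then (2) follows from the displayed formulas.
\end{proof}

\begin{prop}\label{prop:lower}
Assume~\eqref{eqn:N}. Let $S\to W$ be a continuous map of a closed oriented surface representing $(n_a,n_b,n_c,u)$, with all four coordinates nonnegative.
\begin{enumerate}
\item If $u=0$, then
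\[ \chi_-(S)\geq2(n_a+n_b+n_c)+\frac{2}{\tau N}\,\Lambda(n_a,n_b,n_c). \]
\item If $n_c=0$, write $\theta=n_b-\tau n_a$ and $\nu=n_b+\tau^{-1}n_a$. Then for every $\eta\in(0,1]$,
\[ \chi_-(S)\geq2(n_a+n_b)+\frac{2}{d_\eta}\max\{0,\ \eta u-\theta-\eta^2\nu\}. \]
\end{enumerate}
\end{prop}

\begin{proof}
Let $S'$ and $m$ be given by Proposition~\ref{prop:cut}.

For (1), give each boundary curve labeled by a positive word $\mathbf w$ the weight $\Lambda(\mathbf w)$, and give each one labeled by a power $b^i$ the weight $\psi(b^i)=i\psi(b)$. We claim that the total weight on each component $S''$ of $S'$ is at most $-\tau N\chi(S'')$. If $S''$ is not a disc, this follows from the first half of~\eqref{eqn:psi}, Theorem~\ref{thm:bavard}(1), and the inequality $d\leq\tau N$. If $S''$ is a disc, its boundary is a positive word that is trivial in $G$, and the claim is the second half of~\eqref{eqn:psi}. Now sum over components. Since $u=0$, the powers of $b$ contribute nothing, and we get
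\[m\Lambda(n_a,n_b,n_c)\leq-\tau N\chi(S').\]

For (2), no label contains $c$, so all boundary curves of $S'$ are essential and $S'$ has no disc components. Hence $-\chi(S')\geq0$. By Theorem~\ref{thm:bavard}(1) and~\eqref{eqn:psieta}, we also have
\[m(\eta u-\theta-\eta^2\nu)\leq-d_\eta\,\chi(S').\]

In both cases Proposition~\ref{prop:cut}(2) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N$ satisfy~\eqref{eqn:N}, and let $X$ be the double of $W$. Folding gives a retraction $X\to W$, so $H=H_2(W;\Z)$ injects into $H_2(X;\Z)$. Part (1) was shown in Example~\ref{exl:W}. By composing with the retraction, we may apply Proposition~\ref{prop:lower} to any surface in $X$ whose class lies in $H$.

For part (2), let $A=(N,N+1,1,0)$. Then $\Lambda(N,N+1,1)=1-\tau N$, so for every $n\geq1$ Proposition~\ref{prop:lower}(1) gives
\[ \frac{x(nA)}{n}\geq2(2N+2)+\frac{2(1-\tau N)}{\tau N}=4N+2+\frac{2}{\tau N}. \]

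For the reverse inequality, let $k$ be a multiple of the order of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ modulo $N$, so that $N$ divides $\alpha_k$. Put
\[p=\alpha_k/N,\qquad q=\beta_k-p.\]
Since $\alpha_k\leq2\beta_k$, we have $q\geq0$. By Proposition~\ref{prop:surfaces}, the union of $S_k$ with $p$ parallel copies of $P$ and $q$ parallel copies of $Q$ is smoothly embedded. Its class is
\[ \big(\alpha_k+qN,\ \beta_k+(p+q)N,\ p+q,\ 0\big)=\beta_kA, \]
and its complexity is
\[ p(2N+2)+4Nq+2(\alpha_k+\beta_k)+c_0=(4N+2)\beta_k+\frac{2\alpha_k}{N}+c_0. \]
As $k\to\infty$ we have $\beta_k\to\infty$ and $\alpha_k/\beta_k\to\tau^{-1}$. Since $2\tau^{-1}=1+\sqrt5$, part (2) follows.

For part (3), suppose that a piecewise linear function $\ell$ on $H\otimes\R$ agrees with $\|\cdot\|$ on $H$. Consider the cone
\[\mathcal K=\{(n_a,n_b,0,u): n_a,n_b,u\geq0\}.\]
The right-hand side of Proposition~\ref{prop:lower}(2) is continuous and positively homogeneous. It is a lower bound for $\ell$ at the integral points of $\mathcal K$, and hence on all of $\mathcal K$. Let $\mathcal Z\subset\mathcal K$ be the set on which $\ell=2(n_a+n_b)$. This is a finite union of polyhedral cones, and each of its points satisfies
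\[ \eta u\leq\theta+\eta^2\nu\qquad\text{for all }\eta\in(0,1]. \]
Letting $\eta\to0$ shows that $\theta\geq0$ on $\mathcal Z$. At a point of $\mathcal Z$ where $\theta=0$, dividing by $\eta$ first shows that $u=0$. Applying these two facts to finitely many generators of the cones, we find a constant $c_1>0$ such that
\[\theta\geq c_1u\quad\text{on }\mathcal Z.\]

On the other hand, parallel copies of $R_k$ show that the class $(\alpha_k,\beta_k,0,1)$ has stable complexity at most $2(\alpha_k+\beta_k)$. So it lies in $\mathcal Z$ for every $k\geq1$. This class has $u=1$ and $\theta=\theta(\varphi^k(b))=\lambda^{-k}$, which is a contradiction for large $k$.
\end{proof}

\begin{remark}
All that we used about $X$ is that it contains $W$ and retracts onto it, so there are many other manifolds with the same properties. For instance, $Y$ is a graph of aspherical spaces with $\pi_1$-injective edge maps, and so $W$ is aspherical. Replacing the double by Davis's reflection construction~\cite{Davis} shows that the manifold in Theorem~\ref{thm:main} may be taken to be aspherical. Likewise, the conclusions persist, with the same value of $\|A\|$, after connected sum with any closed oriented smooth 4-manifold. In particular, they cannot be removed by stabilizing with copies of $S^2\times S^2$ or by blowing up.
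\end{remark}

\end{document}
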